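\documentclass[12pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\bfz}{{\mathbb Z}}
\newcommand{\bfc}{{\mathbb C}}
\newcommand{\bfr}{{\mathbb R}}
\newcommand{\bfd}{{\mathbb D}}
\newcommand{\bfp}{{\mathbb P}}
\newcommand{\xican}{\xi_{\rm can}}
\newcommand{\cM}{{\mathcal M}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title{On Stein fillings of unit cotangent bundles of hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Sigma$ be a closed surface of negative Euler characteristic. We show that every Stein filling of the canonical contact structure on $ST^*\Sigma$ is diffeomorphic, and in fact Liouville deformation equivalent, to the disk cotangent bundle $DT^*\Sigma$. This extends the uniqueness theorem for Stein fillings of $T^3=ST^*T^2$ to higher genus, where the fillings had been determined only up to $s$-cobordism. For nonorientable $\Sigma$ we also classify the exact, strong and weak fillings. The proof produces two foliations by holomorphic spheres on a partial compactification of the universal cover of the filling.
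\end{abstract}

\section{Introduction}
\label{intro}

A cooriented plane field $\xi=\ker\alpha$ on a closed, oriented 3-manifold is a {\em contact structure} if $\alpha\wedge d\alpha>0$. Two sources of examples will concern us. The first is the unit cotangent bundle $ST^*\Sigma$ of a closed surface, on which the form $\lambda_{\rm can}=p\,dq$ defines the {\em canonical} contact structure $\xican$. The second comes from complex geometry. For a function $\varphi$ on an almost complex manifold put $d^c\varphi=-d\varphi\circ J$, and call $\varphi$ {\em $J$-convex} if $dd^c\varphi(v,Jv)>0$ for all $v\neq0$. A {\em Stein domain} is a compact complex surface $W$ carrying a $J$-convex function which has $\partial W$ as its regular maximal level set. The complex tangencies of $\partial W$ then form a contact structure. The pair $(W,d^c\varphi)$ is an example of a {\em Liouville domain}, that is, a compact manifold with a 1-form $\lambda$ such that $d\lambda$ is symplectic and the vector field $d\lambda$-dual to $\lambda$ points outward along the boundary. (See \cite{CE} for these notions.)

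\begin{definition}
A Stein (resp.\ Liouville) domain $W$, together with a coorientation preserving contactomorphism $\partial W\to(M,\xi)$, is a {\em Stein} (resp.\ {\em exact}) {\em filling} of $(M,\xi)$. Two fillings are {\em Liouville deformation equivalent} if, after they are identified by a diffeomorphism, their 1-forms can be joined by a smooth path of Liouville domain structures.
\end{definition}

The disk bundle $DT^*\Sigma$ is a Stein filling of $(ST^*\Sigma,\xican)$, and one would like to know whether there are others.

\begin{problem}
Determine the Stein fillings of $(ST^*\Sigma,\xican)$.
\end{problem}

For $\Sigma=S^2$ the filling is unique \cite{Mc1,Hi}, while for $\bfr\bfp^2$ there are two diffeomorphism types \cite{Mc1}. The torus was first treated by Stipsicz \cite{S1}, who proved that a Stein filling $W$ of $T^3=ST^*T^2$ has $b_1(W)=2$ and intersection form $\langle0\rangle$, and then \cite{S2} that it is homeomorphic to $D^2\times T^2$. The diffeomorphism conjectured in \cite{S1} was found by Wendl.

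\begin{theorem}[\cite{W1}]
Every minimal strong symplectic filling of $T^3$, in particular every Stein filling, is symplectic deformation equivalent to $DT^*T^2$. \qed
\end{theorem}

Less has been known when $\chi(\Sigma)<0$. Sivek and Van Horn-Morris \cite{SV} showed that for orientable $\Sigma$ a Stein filling is $s$-cobordant rel boundary to $DT^*\Sigma$, and Li and Ozbagci \cite{LO} did the same for nonorientable $\Sigma$. As pointed out in \cite{SV}, this does not determine even the homeomorphism type, because hyperbolic surface groups are not known to be good in the sense of Freedman. In the orientable case Li, Mak and Yasui \cite{LMY} computed the homology and the intersection form of all exact fillings and conjectured that these are diffeomorphic to $DT^*\Sigma$. Wendl \cite[Conjecture~9.23]{W2} conjectured that they are Liouville deformation equivalent to it. Our main result proves both conjectures for Stein fillings.

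\begin{theorem}\label{main}
Let $\Sigma$ be a closed, connected surface, orientable or not, with $\chi(\Sigma)<0$. If $W$ is a Stein filling of $(ST^*\Sigma,\xican)$, then the contactomorphism $\partial W\to ST^*\Sigma$ extends to a diffeomorphism $W\to DT^*\Sigma$. Moreover, $W$ is Liouville deformation equivalent to $(DT^*\Sigma,\lambda_{\rm can})$.
\end{theorem}

\begin{remark}
It follows that the completion of $W$ is exact symplectomorphic to $T^*\Sigma$. The theorem also applies to Weinstein fillings, since these can be deformed to Stein fillings. (For both facts see \cite{CE}.) On the other hand, it fails for strong symplectic fillings when $\Sigma$ is orientable: these can have arbitrarily large $b_2^+$ \cite{LMY} and any finitely presented fundamental group \cite{GZ}.
\end{remark}

We will deduce Theorem~\ref{main} from the following statement, whose precise form is Proposition~\ref{foliation}.

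\begin{theorem}\label{double}
Let $W$ be as in Theorem~\ref{main}. Its complex structure extends to an almost complex structure $J$ on $W\cup([0,\infty)\times\partial W)$ whose universal cover carries two transverse foliations by $J$-holomorphic disks. Each leaf of the first meets each leaf of the second exactly once, and the pair of foliations is invariant under deck transformations.
\end{theorem}

In the nonorientable case, known results on planar contact manifolds then complete the classification.

\begin{theorem}\label{nonor}
Suppose that $\Sigma$ is nonorientable and $\chi(\Sigma)<0$. Then $DT^*\Sigma$ is the only Stein filling, the only exact filling and the only minimal strong filling of $(ST^*\Sigma,\xican)$, up to Stein, Liouville and strong symplectic deformation equivalence, respectively. Every weak filling is symplectic deformation equivalent to $DT^*\Sigma$ or to a blow-up of it.
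\end{theorem}

\begin{remark}
For orientable $\Sigma$ two questions are left open. We do not treat exact fillings which are not known to be deformable to Stein fillings; by Theorem~\ref{main}, Wendl's conjecture is now equivalent to the existence of such a deformation. We also do not show that the deformation in Theorem~\ref{main} can be chosen through Stein structures.
\end{remark}

The idea of recognizing a 4-manifold from two families of holomorphic curves is due to Gromov \cite{Gr} and McDuff \cite{Mc1}, and it also underlies Wendl's theorem. It does not apply directly here: a filling with $b_2^+>0$ cannot be closed up to a rational or ruled symplectic 4-manifold. We use instead the classical description of $T^*\Sigma$ as a quotient of the bidisk, which appears in the theory of Grauert tubes \cite{LS} and of Levi-flat disk bundles \cite{DO}. We cut a {\em thin} tube around the diagonal out of the bidisk in $\bfp^1\times\bfp^1$ and insert the universal cover of $W$. The resulting almost complex manifold is noncompact and comes with no symplectic form. The new step is an a priori estimate for a pencil of spheres in it (Proposition~\ref{estimate}), which combines the Schwarz lemma with a {\em bounded} $J$-convex function.

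Section~\ref{back} collects the results we quote. The partial compactification is constructed in Section~\ref{enlarge}, and the pencil is studied in Section~\ref{pencil}. Theorems~\ref{double} and~\ref{main} are proved in Section~\ref{fill}, and Theorem~\ref{nonor} in the appendix.

\section{Topological and analytic backgrounds}
\label{back}

From the work on $s$-cobordism mentioned above we need only the homotopy type.

\begin{theorem}[\cite{SV,LO}]\label{homotopy}
If $\chi(\Sigma)<0$, then every Stein filling of $(ST^*\Sigma,\xican)$ is homotopy equivalent to $\Sigma$. \qed
\end{theorem}

The next three theorems hold in any almost complex 4-manifold $(Z,J)$. None of them requires a symplectic form; see also \cite[Chapter~2]{W2}. A {\em $J$-sphere} is a nonconstant $J$-holomorphic map $S^2\to Z$. Embedded $J$-spheres are identified with their images.

\begin{theorem}[\cite{Mc2,MW}]\label{adj}
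Two distinct embedded $J$-spheres meet in finitely many points. Each point contributes positively to the intersection number, and contributes $1$ exactly when it is transverse. A $J$-sphere $S$ which is not a multiple cover satisfies $c_1(S)\leq 2+S\cdot S$, with equality if and only if it is embedded. \qed
\end{theorem}

\begin{theorem}[\cite{Mc1,HLS}]\label{auto}
Let $S$ be an embedded $J$-sphere with $S\cdot S=k\geq0$, and fix $k$ distinct points on it. The $J$-spheres near $S$ passing through these points form a smooth family with two real parameters. The evaluation map of this family is a local diffeomorphism away from the preimages of the $k$ points. \qed
\end{theorem}

\begin{theorem}[\cite{Gr,IS}]\label{compact}
Let $S_n$ be $J$-spheres which lie in a compact subset of $Z$ and have bounded area in some Riemannian metric. Then a subsequence converges to a finite connected union of $J$-spheres. Along this subsequence the images converge in the Hausdorff sense, and the homology classes of the limiting spheres add up to $[S_n]$ for large $n$. \qed
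\end{theorem}

We will often use the following elementary fact.
\begin{quote}
$(\ast)$ Let $h\colon S^2\to\bfp^1$ be continuous, and holomorphic near $h^{-1}(c)$. Then either $h\equiv c$, or $h^{-1}(c)$ consists of $\deg h$ points, counted with their positive multiplicities.
\end{quote}
Indeed, the set of accumulation points of $h^{-1}(c)$ is open and closed.

Let $\bfd$ be the unit disk with its metric of curvature $-1$, distance function $d$ and area form $\sigma$. The last tool is a construction of Earle and McMullen, which we recall in the form we need.

\begin{lemma}[\cite{EM}]\label{isotopy}
Fix $k<1$. Consider the orientation preserving diffeomorphisms $h$ of $\bfd$ with $\sup_z d(h(z),z)<\infty$ whose Beltrami coefficient satisfies $|\mu_h|\leq k$. To each of them one can assign orientation preserving diffeomorphisms $h_\tau$ of $\bfd$, $\tau\in[0,1]$, so that $h_0=h$, $h_1={\rm id}$, and $(\gamma h\gamma^{-1})_\tau=\gamma h_\tau\gamma^{-1}$ for all $\gamma\in{\rm Aut}(\bfd)$. The map $(h,\tau)\mapsto h_\tau$ is continuous for $C^\infty$ convergence on compact sets.
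\end{lemma}

\begin{proof}
Let $g_\tau$ be the quasiconformal homeomorphism of $\overline\bfd$ with Beltrami coefficient $(1-\tau)\mu_h$ which fixes $1,i,-1$. It is a diffeomorphism of $\bfd$ and depends continuously on $(h,\tau)$, both uniformly on $\overline\bfd$ and in $C^\infty$ on compact subsets of $\bfd$ \cite{AB,EE}. Let $E(g_\tau)$ be the barycentric extension of its boundary values. By \cite{DE} this is a diffeomorphism of $\bfd$ which depends continuously, in $C^\infty$ on compact sets, on the boundary values. Furthermore $E({\rm id})={\rm id}$, and $E$ commutes with composition by ${\rm Aut}(\bfd)$ on either side. Set $h_\tau=E(g_\tau)^{-1}\circ g_\tau$. Since $h$ is the identity on the circle, $h_0=h$. Composing $g_\tau$ on the left with an automorphism does not change $h_\tau$, and this gives the equivariance.
\end{proof}

\section{Enlarging the filling}
\label{enlarge}

Write $\Sigma=\bfd/\Gamma$, where $\Gamma$ is a group of isometries, and let $\Gamma^+\subset\Gamma$ be the orientation preserving subgroup. Let $Y=ST^*\Sigma$, with canonical contact form $\alpha$. Tangent and cotangent vectors are identified by the metric.

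We begin with the model. For $w\in\bfp^1$ put $\hat w=1/\bar w$. In $P=\bfp^1\times\bfp^1$, with coordinates $(z,w)$, consider
$$\Omega=\{|z|<1<|w|\},\qquad \Lambda=\{(z,z):|z|=1\},\qquad q=z/w .$$
The pair $(z,\hat w)$ identifies $\Omega$ with $\bfd\times\bfd$. We give $\Omega$ the product metric, whose K\"ahler form is $\omega_0=z^*\sigma-\hat w^*\sigma$, and set
$$r=d(z,\hat w),\qquad \Omega_R=\{r\leq R\}\subset\Omega .$$
The closure of $\Omega_R$ in $P$ is $\Omega_R\cup\Lambda$. An isometry $\gamma$ of $\bfd$ extends to $\bfp^1$. We let it act on $P$ by $(z,w)\mapsto(\gamma z,\gamma w)$ if it preserves orientation, and by $(z,w)\mapsto(\gamma\hat w,\widehat{\gamma z})$ otherwise. This action is holomorphic and preserves $\Omega$, $\Lambda$, $r$ and the metric.

On $\Omega$ the distance formula reads
\begin{equation}\label{dist}
\cosh^2(r/2)=\frac{|1-q|^2}{(1-|z|^2)(1-|\hat w|^2)} .
\end{equation}
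Since $\log|1-q|$ is pluriharmonic, $\omega_0=d\lambda_0$ with $\lambda_0=d^c\log\cosh^2(r/2)$. For a point with $r>0$, let $v$ be the unit tangent field of the geodesic from $\hat w$ to $z$, and let $j$ be rotation by $\pi/2$. Recording $r$ and the value of $jv$ at the midpoint identifies $\{r>0\}/\Gamma$ with $(0,\infty)\times Y$. For a tangent vector $(X_1,X_2)$ of $\bfd\times\bfd$ we have $J(X_1,X_2)=(jX_1,-jX_2)$, hence $d^cr(X_1,X_2)=\langle X_1,jv\rangle+\langle X_2,jv\rangle$. The Jacobi equation now gives
$$d^cr=2\cosh(r/2)\,\alpha,\qquad\lambda_0=2\sinh(r/2)\,\alpha .$$
Thus $(\Omega/\Gamma,\lambda_0)$ is $(T^*\Sigma,\lambda_{\rm can})$ with $|p|=2\sinh(r/2)$, and $\Omega_R/\Gamma$ is a disk cotangent bundle. The forms $dr\wedge\alpha$ and $d\alpha$ are of type $(1,1)$ and have complementary kernels. They are nonnegative, since $\omega_0$ is positive. Therefore an increasing function $\chi(r)$ is $J$-convex on $\{r>0\}$ if and only if $\nu'>0$, where
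\begin{equation}\label{nu}
d^c\chi(r)=\nu(r)\,\alpha,\qquad \nu=2\chi'\cosh(r/2).
\end{equation}

Now fix $r_0=1/4$ and $\kappa=\cosh(r_0/2)$, and consider the Stolz region
$$U=\{c\in\bfd:\ |1-c|\leq\kappa(1-|c|)\}.$$

\begin{lemma}\label{stolz}
For $c\in U$ we have $|\arg(1-c)|\leq\pi/16$. On $\Omega_{r_0}$ we have
$$q\in U,\qquad |z|\leq1-\tfrac14|1-q|,\qquad |w|\geq1+\tfrac14|1-q| .$$
\end{lemma}

\begin{proof}
For $c\in U$ we have $\cos\arg(1-c)\geq(1-|c|)/|1-c|\geq1/\kappa>\cos(\pi/16)$. Put $a=1-|z|^2$ and $b=1-|\hat w|^2$. By \eqref{dist}, on $\Omega_{r_0}$,
$$|1-q|\leq\kappa\sqrt{ab}\leq\kappa(a+b)/2\leq\kappa(1-|q|).$$
The function $\log(1-|z|^2)$ is 1-Lipschitz for $d$, so $\min(a,b)\geq e^{-r_0/2}\sqrt{ab}\geq|1-q|/2$. Hence $1-|z|$ and $1-|\hat w|$ are both at least $|1-q|/4$.
\end{proof}

From now on $W$ is a fixed Stein filling of $(Y,\xican)$. Let $W^+=W\cup([0,\infty)\times Y)$. If $t$ is the coordinate on $[0,\infty)$, we identify $\{t\geq1\}$ with $\{r\geq r_0/2\}/\Gamma$ by $t=1+r-r_0/2$. For $R\geq r_0$ let $W_R$ be the complement of $\{r>R\}$ in $W^+$. Shrinking the collar gives a diffeomorphism $W_R\to W$ which is the identity of $Y$ on the boundary.

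\begin{lemma}\label{phi}
There are an almost complex structure $J$ on $W^+$ and a $J$-convex function $\varphi\colon W^+\to[-1,0]$ with the following properties. The structure $J$ is the given one on $W$ and the model one on $\{r\geq r_0/2\}$. On the latter set $d^c\varphi=\nu(r)\alpha$ with $\nu,\nu'>0$. Each $(W_R,d^c\varphi)$ is Liouville deformation equivalent to $W$.
\end{lemma}

\begin{proof}
Denote by $t$ also the $J$-convex function on $W$, normalized to vanish on $\partial W$. Its gradient is the Liouville field of $d^ct$. The gradient lines therefore give a collar $[-\varepsilon,0]\times Y$ on which $d^ct$ is a positive multiple of $\alpha$.

Call $J$ {\em adapted} if $d^ct$ is a positive multiple of $\alpha$ and $d\alpha$ is positive on the complex line $\xi=\ker dt\cap\ker\alpha$. Such a $J$ is the same as a vector field $J\partial_t$, tangent to the levels of $t$ and with $\alpha(J\partial_t)>0$, together with a positively oriented complex structure on $\xi$. These data are sections of a bundle with contractible fibers. The structures given for $-\varepsilon\leq t\leq0$ and for $t\geq1$ are adapted, so we can join them by an adapted $J$ over $0\leq t\leq 1$.

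The form $dd^ct$ is then positive on $\xi$, and $dd^c\chi(t)=\chi'\,dd^ct+\chi''\,dt\wedge d^ct$. Choose $\chi$ with $\chi'>0$, with $\chi(t)=t$ for $t\leq-\varepsilon$, with $\chi''\geq0$ on $[-\varepsilon,0]$, and with $\chi''/\chi'$ large on $[0,2]$. Then $\chi(t)$ is $J$-convex on $\{t\leq2\}$. For $1\leq t\leq2$ the function $\nu$ of \eqref{nu} satisfies $\nu,\nu'>0$. Continue $\nu$ to a bounded function with $\nu'>0$ for all larger $r$, and continue $\chi$ by \eqref{nu}. Since $1/\cosh(r/2)$ is integrable, $\chi$ is bounded. An increasing affine function of $\chi(t)$ is the required $\varphi$. The sublevel sets $\{t\leq t_0\}$, $t_0\geq-\varepsilon$, together with a rescaling of the form, give the Liouville deformation.
\end{proof}

Next we pass to the universal cover $V$ of $W^+$. A Stein domain has no handles of index above 2, so $\pi_1(Y)\to\pi_1(W)$ is onto. By Theorem~\ref{homotopy}, $\pi_1(W)$ is a hyperbolic surface group, and so it has no nontrivial cyclic normal subgroup. Hence the circle fiber is null-homotopic in $W$. The induced surjection $\Gamma\to\pi_1(W)$ is an isomorphism, because surface groups are Hopfian. Consequently $\Gamma$ is the deck group of $V$, and
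$$V=K\cup(\Omega\setminus\Omega_{r_0}),$$
where $K$ is the preimage of $W_{r_0}$. By Theorem~\ref{homotopy}, $K$ and $V$ are contractible.

Since $\Omega_{r_0/2}/\Gamma$ is a $K(\Gamma,1)$, the identification of the ends of $W^+$ and $\Omega/\Gamma$ extends to a map $W^+\to\Omega/\Gamma$. After smoothing and lifting it we obtain a smooth equivariant map $\Pi\colon V\to\Omega$ which is the identity near the closure of $V\setminus K$ and satisfies $\Pi(K)\subset\Omega_{r_0}$. Define
$$Z=K\cup\bigl(P\setminus(\Lambda\cup\Omega_{r_0})\bigr).$$
This is an almost complex 4-manifold without boundary, on which $\Gamma$ acts preserving $J$. The map $\Pi$ extends by the identity to a proper equivariant map $\Pi\colon Z\to P\setminus\Lambda$. We write $z,w,q$ also for the compositions of these functions with $\Pi$. They are holomorphic off $K$, and on $K$ they satisfy the conclusions of Lemma~\ref{stolz}. Put
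$$Z_1=\{|z|<1\},\qquad Z_2=\{|w|>1\},\qquad\mbox{so that }\ V=Z_1\cap Z_2 .$$

The {\em bidegree} of a sphere $u\colon S^2\to Z$ is the pair $(\deg z\circ u,\deg w\circ u)$. As $K$ and $\Omega_{r_0}$ are contractible, the Mayer--Vietoris sequence shows that $\Pi_*\colon H_2(Z)\to H_2(P\setminus\Lambda)$ is an isomorphism. A proper map of degree one with this property preserves intersection numbers. So spheres of bidegrees $(a,b)$ and $(a',b')$ have intersection number $ab'+a'b$.

\begin{lemma}\label{bidegree}
The bidegree $(a,b)$ of a $J$-sphere satisfies $a,b\geq0$ and $(a,b)\neq(0,0)$. If $a=0$, its image either lies in $Z_1$ or equals $\{z=c\}$ for some $|c|>1$. If $b=0$, its image either lies in $Z_2$ or equals $\{w=c\}$ for some $|c|<1$.
\end{lemma}

\begin{proof}
Apply $(\ast)$ to $z\circ u$ and the values $c$ with $|c|\geq1$, whose preimages avoid $K$. It gives $a\geq0$, and shows that if $a=0$ and such a $c$ is attained, then $z\circ u\equiv c$. Here $|c|=1$ is impossible, since then $\{z=c\}\subset Z$ is a copy of $\bfc$. The same argument applies to $w$. Finally, a $J$-sphere of bidegree $(0,0)$ would lie in $V$, where the exact form $dd^c\varphi$ tames $J$.
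\end{proof}

The next lemma says that $\varphi$ controls the failure of $\Pi$ to be holomorphic.

\begin{lemma}\label{error}
There is a constant $A$ with the following property. Let $\Phi$ be a holomorphic function on $\Omega$ with $|{\rm Im}\,\Phi|\leq\pi/2$, and let $u(s+it)$ be a local $J$-holomorphic curve in $V$. Then $f+i\vartheta=\Phi\circ\Pi\circ u$ satisfies
$$|\Delta f|\leq A\,\Delta(\varphi\circ u),\qquad (\partial_sf-\partial_t\vartheta)^2\leq A\,\Delta(\varphi\circ u).$$
\end{lemma}

\begin{proof}
For any function $\psi$ we have $\Delta(\psi\circ u)=dd^c\psi(\partial_su,J\partial_su)$. At points mapped outside $K$ the left hand sides vanish and the right hand sides are nonnegative. By the Cauchy estimates and the homogeneity of $\Omega$, the first and second covariant derivatives of $\Phi$ are bounded by a universal constant. Give $V$ a $\Gamma$-invariant metric. Since $K/\Gamma$ is compact and $\Pi$ is equivariant, $d(\Phi\circ\Pi)$ and $dd^c({\rm Re}\,\Phi\circ\Pi)$ are bounded on $K$, independently of $\Phi$. By compactness again, $dd^c\varphi(v,Jv)$ is bounded below on unit vectors $v$ over $K$.
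\end{proof}

\section{A pencil of spheres}
\label{pencil}

Consider the points $p_0=(0,0)$ and $p_\infty=(\infty,\infty)$ of $Z\setminus V$, and the connected open set
$$Z'=\{|z|<|w|\}\subset Z,$$
which contains $V$. Let $\cM$ be the space of embedded $J$-spheres of bidegree $(1,1)$ which pass through $p_0$ and $p_\infty$ and meet $Z'$. For $c\in\bfd\setminus U$ the curve $E_c=\{z=cw\}\subset P$ avoids $\Omega_{r_0}\cup\Lambda$, so it belongs to $\cM$.

\begin{lemma}\label{dichotomy}
For $S\in\cM$ the function $q$ extends to a smooth map $S\to\bfd$ which is holomorphic on $S\setminus K$. Either $S=E_c$ for some $c\in\bfd\setminus U$, or $q(S)\subset U$.
\end{lemma}

\begin{proof}
By $(\ast)$, the only zero of $w$ on $S$ is a simple one at $p_0$, and the only pole of $z$ is a simple one at $p_\infty$. So $q=z/w$ extends holomorphically, with finite values, over both points. It omits $\infty$ and therefore has degree zero. If it takes a value $c\notin U$, then $q^{-1}(c)$ avoids $K$, and $(\ast)$ gives $q\equiv c$. In that case $|c|<1$, because $S$ meets $Z'$.
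\end{proof}

The spheres with $q(S)\subset U$ can leave compact subsets of $Z$ only by approaching $\Lambda$, where $q=1$. The following estimate shows that no part of such a sphere can do so unless all of it has $q$ close to 1.

\begin{proposition}\label{estimate}
There is a constant $c_0>0$ such that every $S\in\cM$ with $q(S)\subset U$ satisfies
$$\min_S|1-q|\ \geq\ c_0\,\max_S|1-q|^2 .$$
\end{proposition}

\begin{proof}
Let $m=\min_S|1-q|\in(0,2)$, and write $\log(1-q)=f+i\vartheta$ on $S$. By Lemma~\ref{stolz} we have $|\vartheta|\leq\pi/16$, and the sets
$$S\cap\{|w|<1+m/4\},\qquad S\cap\{|1/z|<1+m/4\}$$
avoid $K$. By $(\ast)$, the functions $w$ and $1/z$ map these sets, respectively, biholomorphically onto the disk of radius $1+m/4$. In particular $D_0=S\cap\{|w|\leq1\}$ and $D_\infty=S\cap\{|z|\geq1\}$ are smooth closed disks. They are disjoint, since $|q|<1$. Their complement is the annulus $S\cap V$, whose closure we identify conformally with $[0,\ell]\times\bfr/2\pi\bfz$. We bound the oscillation of $f$ on $S$ in three steps.

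\smallskip\noindent{\em The two disks.} The hyperbolic metric of the strip $\{|{\rm Im}|<\pi/16\}$ is at least 8 times the Euclidean one. We apply the Schwarz--Pick lemma to $f+i\vartheta$ on the disk of radius $1+m/4$. On $D_0$ it gives
$$|f-f(p_0)|\leq\frac18\log\frac{2+m/4}{m/4}\leq\frac18\log\frac{10}m ,$$
and likewise on $D_\infty$. So on each of the two disks the oscillation of $f$ is at most $\frac14\log(10/m)$.

\smallskip\noindent{\em Comparison of the two disks.} Let $\bar f(s)$ and $\bar\varphi(s)$ be the averages of $f$ and $\varphi$ over $\{s\}\times\bfr/2\pi\bfz$. We apply Lemma~\ref{error} to $\Phi=\log(1-q)$ and average. As $\partial_t\vartheta$ has average zero, on $(0,\ell)$ we obtain
$$|\bar f''|\leq A\bar\varphi'',\qquad (\bar f')^2\leq A\bar\varphi'' .$$
The function $\bar\varphi$ is convex with values in $[-1,0]$, so $|\bar\varphi'|\leq3/\ell$ on $[\ell/3,2\ell/3]$. By the Cauchy--Schwarz inequality,
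$$|\bar f(2\ell/3)-\bar f(\ell/3)|^2\leq\frac\ell3\int_{\ell/3}^{2\ell/3}A\bar\varphi''\,ds\leq2A .$$
Let $L$ be the affine function which agrees with $\bar f$ at $0$ and $\ell$. The functions $\pm(\bar f-L)+A\bar\varphi$ are convex and have nonpositive limits at both ends. Hence $|\bar f-L|\leq A$, and
$$|\bar f(\ell)-\bar f(0)|=3\,|L(2\ell/3)-L(\ell/3)|\leq C_1:=3(\sqrt{2A}+2A).$$
Together with the first step, this bounds the oscillation of $f$ on $D_0\cup D_\infty$ by $\frac12\log(10/m)+C_1$.

\smallskip\noindent{\em The annulus.} By Lemma~\ref{error} the functions $\pm f+A\varphi$ are subharmonic on $S\cap V$. Since $-1\leq\varphi\leq0$, the maximum principle shows that $f$ exceeds its maximum on the boundary of the annulus by at most $A$, and falls below its minimum there by at most $A$.

\smallskip
With $M=\max_S|1-q|$ and $C=C_1+2A$ we have proved
$$\log\frac Mm\leq\frac12\log\frac{10}m+C .$$
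That is, $m\geq M^2/(10e^{2C})$.
\end{proof}

\begin{remark}
The constant $A$ depends on $W$ and may be very large, but it enters only additively. The coefficient of $\log(1/m)$ has to be less than 1, and it depends only on the opening angle of $U$. This is why we glued $W$ into a thin tube.
\end{remark}

\begin{proposition}\label{area}
Let $Q\subset\bfd$ be compact. The spheres $S\in\cM$ with $q(S)\cap Q\neq\emptyset$ lie in a compact subset of $Z$ and have bounded area.
\end{proposition}

\begin{proof}
For any compact $Q'\subset\bfd$ the set $\{q\in Q'\}\cup\{p_0,p_\infty\}$ is compact in $Z$, since the corresponding subset of $P$ is closed and misses $\Lambda$, and $\Pi$ is proper. This settles the case of the spheres $E_c$. For the others, Proposition~\ref{estimate} gives $|1-q|\geq m_0$ on $S$, with $m_0>0$ depending only on $Q$. As $\{c\in U:|1-c|\geq m_0\}$ is compact, the first claim follows.

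Let $\delta=m_0/8$. As in the previous proof, $S\cap\{|w|<1+2\delta\}$ is the graph $z=w\,q(w)$ of a holomorphic function, and $|q|<1$. By the Cauchy estimates the disk $S\cap\{|w|\leq1+\delta\}$ has bounded area and boundary length. The same holds for $S\cap\{|1/z|\leq1+\delta\}$. These two disks are disjoint: at a common point we would have $1-|q|<2\delta$, whereas $1-|q|\geq m_0/\kappa$ on $S$. The rest of $S$ is an annulus in the compact set $\{|1/z|\geq1+\delta,\ |w|\geq1+\delta\}\subset V$. Its area is at most a constant times the integral of $dd^c\varphi$ over it. By Stokes' theorem this integral is at most a constant times the length of its boundary.
\end{proof}

We can now show that the pencil has a reducible member.

\begin{proposition}\label{nodal}
For every $a\in\bfd$ there are embedded $J$-spheres $F_a\subset Z_1$ and $H_a\subset Z_2$, of bidegrees $(0,1)$ and $(1,0)$, with $(a,a)\in F_a$ and $(\hat a,\hat a)\in H_a$.
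\end{proposition}

\begin{proof}
Replace $\Pi$ by $\gamma\circ\Pi$, where $\gamma\in{\rm Aut}(\bfd)$ takes $a$ to 0. This changes neither $K$, $Z_1$, $Z_2$ nor the bidegrees, and Lemmas~\ref{stolz}, \ref{bidegree} and~\ref{error} remain valid. Equivariance of $\Pi$ is not otherwise used in this section. So we may assume that $a=0$.

The spheres in $\cM$ have self-intersection 2. By Theorem~\ref{auto}, $\cM$ is a 2-manifold, and by Theorem~\ref{adj} two distinct members meet only at $p_0$ and $p_\infty$. Hence the union $O$ of the sets $S\setminus\{p_0,p_\infty\}$, $S\in\cM$, is open, and it is a locally trivial bundle over $\cM$ with fiber $\bfc^*$. By Lemma~\ref{dichotomy}, $O\subset Z'$.

We claim that $O\neq Z'$. Otherwise $\cM$ is connected. It is noncompact, since the continuous function $S\mapsto|q|_S(p_0)|<1$ tends to 1 along $E_c$ as $c\to-1$. So $\pi_2(\cM)=0$, and the fundamental group of a fiber injects into $\pi_1(Z')$. But for the fiber in $E_{-1/2}$ this group is generated by the loop $|w|=3/2$, which lies in the simply connected set $V\subset Z'$. This contradiction proves the claim.

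As $Z'$ is connected, there is a point $x\in Z'\setminus O$ which is a limit of points $x_n\in S_n\cap Z'$ with $S_n\in\cM$. Since $q(x_n)\to q(x)\in\bfd$, Proposition~\ref{area} and Theorem~\ref{compact} apply. A subsequence of the $S_n$ converges to a union of $J$-spheres which contains $p_0$, $p_\infty$ and $x$ and lies in $\{|z|\leq|w|\}$. Its total bidegree is $(1,1)$, and its total Chern number is 4 by Theorem~\ref{adj}. By Lemma~\ref{bidegree} it consists of one or two spheres, none of them a multiple cover.

A single sphere would be embedded by Theorem~\ref{adj}. It would then belong to $\cM$, contrary to $x\notin O$. So there are two spheres $F$ and $H$, of bidegrees $(0,1)$ and $(1,0)$. Both have self-intersection 0, hence $c_1\leq2$. The sum of their Chern numbers is 4, so both are embedded. The spheres $\{z=c\}$ with $|c|>1$ and $\{w=c\}$ with $|c|<1$ do not lie in $\{|z|\leq|w|\}$. Lemma~\ref{bidegree} therefore gives $F\subset Z_1$ and $H\subset Z_2$. Finally $p_0\notin Z_2$ and $p_\infty\notin Z_1$, so $p_0\in F$ and $p_\infty\in H$.
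\end{proof}

\section{Stein fillings of $ST^*\Sigma$}
\label{fill}

The group $\Gamma$ now turns the spheres of Proposition~\ref{nodal} into foliations. Recall that $(z,\hat w)$ identifies $\Omega$ with $\bfd\times\bfd$.

\begin{proposition}\label{foliation}
There are smooth submersions $\zeta\colon Z_1\to\bfd$ and $\eta\colon Z_2\to\bfd$ with $\zeta^{-1}(a)=F_a$ and $\eta^{-1}(a)=H_a$. The map $\Psi=(\zeta,\eta)\colon V\to\Omega$ is a $\Gamma$-equivariant diffeomorphism, and $\Psi^*\omega_0$ tames $J$.
\end{proposition}

\begin{proof}
Embedded $J$-spheres of bidegree $(0,1)$ have intersection number 0 with one another, so any two are equal or disjoint. Let $F\subset Z_1$ be such a sphere. By $(\ast)$, its part over a neighborhood of $\{|w|\leq1\}$ is the graph of a holomorphic function $z(w)$, and $|z(w)|<1$. By Rouch\'e's theorem $F$ meets the holomorphic disk $D=\{(b,b):|b|<1\}$ exactly once, and transversely. Thus the spheres $F_a$ are distinct, and every such $F$ is one of them.

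By Theorem~\ref{auto} the spheres near $F_a$ foliate a neighborhood of $F_a$, and they are smoothly parametrized by their intersection points with $D$. So the union $O_1$ of all the $F_a$ is open, and $\zeta\colon O_1\to\bfd$ is a smooth bundle of spheres. Uniqueness gives $\gamma F_a=F_{\gamma a}$ for $\gamma\in\Gamma^+$, hence $O_1/\Gamma^+$ is compact. The action of $\Gamma^+$ on $Z_1$ is proper, since $z\colon Z_1\to\bfd$ is equivariant. Therefore $O_1$ is closed in the connected manifold $Z_1$, and $O_1=Z_1$. The same argument, with $(1/w,1/z)$ in place of $(z,w)$, produces $\eta$.

If $\gamma\in\Gamma$ reverses orientation, then it interchanges the two bidegrees and maps $(a,a)$ to $(\widehat{\gamma a},\widehat{\gamma a})$. So $\gamma F_a=H_{\gamma a}$ and $\gamma H_a=F_{\gamma a}$. This shows that $\Psi$ is equivariant. Since $F_a\cdot H_b=1$, these two spheres meet exactly once, transversely, at a point of $Z_1\cap Z_2=V$. Hence $\Psi$ is a diffeomorphism.

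The kernel of $d\zeta$ is a complex line. So $\zeta^*\sigma(v,Jv)$ vanishes precisely for $v\in\ker d\zeta$, and otherwise has a sign which is constant on $Z_1$. This sign is positive, because $\zeta=z$ on $D$. The same holds for $-\eta^*\sigma$, because $\eta=\hat w$ on $\{(b,b):|b|>1\}$. The two kernels are complementary, so $\Psi^*\omega_0=\zeta^*\sigma-\eta^*\sigma$ tames $J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{double}]
The leaves are the sets $F_a\cap V$ and $H_b\cap V$. Each is the complement of a closed disk in a sphere, and the remaining assertions are contained in Proposition~\ref{foliation}.
\end{proof}

So far we have identified the open manifold $W^+$ with $T^*\Sigma$. To treat the compact filling we must correct $\Psi$ near infinity.

\begin{proposition}\label{straight}
There is a $\Gamma$-equivariant diffeomorphism $\Psi'\colon V\to\Omega$ which is the identity where $r$ is large, and for which $\Psi'^*\omega_0$ tames $J$.
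\end{proposition}

\begin{proof}
Let $B=\bfd\times S^1$ be the boundary of $V$ in $Z_1$. For $R\geq r_0$ put $N_R=\{r\geq R\}\cup B$. The quotients $N_R/\Gamma^+$ are compact, and they form a basis of neighborhoods of $B/\Gamma^+$ in $(V\cup B)/\Gamma^+$.

For $w\in S^1$, each $F_a$ meets the holomorphic disk $\bfd\times\{w\}$ once, transversely. So $h_w=\zeta(\cdot,w)$ is an orientation preserving diffeomorphism of $\bfd$, and $h_{\gamma w}=\gamma h_w\gamma^{-1}$ for $\gamma\in\Gamma^+$. Since $B/\Gamma^+$ is compact, both $d(h_w(z),z)$ and the dilatation of $h_w$ are uniformly bounded. By Lemma~\ref{isotopy}, the formula $(z,w,\tau)\mapsto(h_w)_\tau(z)$ defines a $\Gamma^+$-equivariant homotopy of maps $B\to\bfd$ from $\zeta$ to $z$. It is continuous together with its derivatives in the variable $z$, and its Jacobian in this variable is positive.

Make the homotopy stationary near $\tau=0$ and $\tau=1$, and smooth it on the compact manifold $B/\Gamma^+\times[0,1]$ without changing its ends. Mollification approximates the $z$-derivatives uniformly, so the Jacobian stays positive. Then extend it to a collar of $B/\Gamma^+$. For some $R_1$ we obtain a smooth equivariant homotopy
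$$\zeta_\tau\colon N_{R_1}\to\bfd,\qquad\zeta_0=\zeta,\quad\zeta_1=z,$$
with positive Jacobian in the variable $z$. We measure its derivatives on $\{r\geq R_1\}$ in the hyperbolic metrics. By equivariance it is enough to work on a compact subset of $N_{R_1}$, and we find:
\begin{itemize}
\item the derivatives in $\tau$ and in $z$ are bounded, and the Jacobian in $z$ is bounded below by a positive constant;
\item the derivative in $w$ tends to 0 uniformly as $r\to\infty$.
\end{itemize}
The second statement holds because $\zeta_\tau$ is smooth up to $B$, while the Euclidean length of a hyperbolic unit vector in the $w$-direction tends to 0 at $B$.

If $\Sigma$ is orientable, we construct in the same way a homotopy $\eta_\tau$ from $\eta$ to $\hat w$, with the roles of $z$ and $\hat w$ interchanged, increasing $R_1$ if necessary. If not, we set $\eta_\tau=\gamma^{-1}\circ\zeta_\tau\circ\gamma$ for any $\gamma\in\Gamma\setminus\Gamma^+$; this does not depend on $\gamma$. In both cases $(\zeta_\tau,\eta_\tau)$ is $\Gamma$-equivariant.

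Given $\varepsilon>0$, choose $R_2>R_1$ so that on $\{r\geq R_2\}$ the $w$-derivative of $\zeta_\tau$ and the $z$-derivative of $\eta_\tau$ are smaller than $\varepsilon$. Choose a smooth function $\beta\colon\bfr\to[0,1]$ with $|\beta'|\leq\varepsilon$ which vanishes on $(-\infty,R_2]$ and equals 1 on $[R_3,\infty)$ for some $R_3$. Define $\Psi'=(\zeta_{\beta(r)},\eta_{\beta(r)})$ on $\{r\geq R_2\}$, and $\Psi'=\Psi$ elsewhere. Since $|dr|\leq\sqrt2$, on $\{r\geq R_2\}$ we have
$$\Psi'^*\omega_0=\rho_1\,z^*\sigma-\rho_2\,\hat w^*\sigma+O(\varepsilon).$$
Here the functions $\rho_1,\rho_2$ have a positive lower bound, and neither this bound nor the implied constant depends on $\varepsilon$. For small $\varepsilon$ this form tames $J$. On the rest of $V$ taming follows from Proposition~\ref{foliation}.

In particular $\Psi'$ is a local diffeomorphism. The induced map $W^+\to\Omega/\Gamma$ is the identity on $\{r\geq R_3\}$, so it is proper and hence a covering. It has one sheet, since a point with $r$ sufficiently large has only one preimage. So it is a diffeomorphism, and so is its lift $\Psi'$.
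\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose $R>R_3$. The map $\Psi'$ induces a diffeomorphism of $W_R$ onto the disk cotangent bundle $\Omega_R/\Gamma$ which is the identity of $Y$ on the boundary. This proves the first assertion. On $W_R$ consider the forms
$$\lambda_\tau=(1-\tau)\,d^c\varphi+\tau\,\Psi'^*\lambda_0,\qquad0\leq\tau\leq1 .$$
Each $d\lambda_\tau$ tames $J$ and is therefore symplectic. Near the boundary $\lambda_\tau=\nu_\tau(r)\alpha$, where $\nu_\tau=(1-\tau)\nu+2\tau\sinh(r/2)$. The Liouville field there is $(\nu_\tau/\nu_\tau')\partial_r$, which points outward. So $(W_R,d^c\varphi)$ is Liouville deformation equivalent to $(\Omega_R/\Gamma,\lambda_0)$, and hence to $(DT^*\Sigma,\lambda_{\rm can})$. Lemma~\ref{phi} completes the proof.
\end{proof}

\begin{remarks}
\begin{enumerate}
\item Integrability of the complex structure was not used in the analysis. The Stein condition entered through the topology of $W$ (Theorem~\ref{homotopy} and the surjectivity of $\pi_1(Y)\to\pi_1(W)$) and through the bounded $J$-convex function of Lemma~\ref{phi}. A general exact filling is not known to provide either.
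\item The conclusion of Theorem~\ref{main} is specific to $\xican$. For $\Sigma$ orientable of genus $g\geq2$, the oriented 3-manifold $ST^*\Sigma$ also carries $S^1$-invariant Stein fillable contact structures. Their fillings are Lefschetz fibrations with annular fibers, classified in \cite{LVW}.
\end{enumerate}
\end{remarks}

\section{Appendix: Fillings for nonorientable surfaces}
\label{app}

For nonorientable $\Sigma$, Oba and Ozbagci \cite{OO} showed that $(ST^*\Sigma,\xican)$ is supported by a planar open book. Li and Ozbagci \cite{LO} used this to pass from Stein fillings to weak ones, and we do the same, using the following two results.

\begin{theorem}[\cite{W1,LVW}]\label{planar}
For a planar contact 3-manifold, consider the Stein fillings, the exact fillings and the minimal strong fillings, each up to the corresponding deformation equivalence. The natural maps from the first of these sets to the second and from the second to the third are bijections. \qed
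\end{theorem}

\begin{theorem}[\cite{NW}]\label{weak}
Every weak filling of a planar contact 3-manifold is symplectic deformation equivalent to a Stein filling or to a blow-up of one. \qed
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{nonor}]
By Theorem~\ref{main}, the image of the first map of Theorem~\ref{planar} is the single class of $DT^*\Sigma$. Both maps are bijections, so each of the three sets has exactly one element. The statement about weak fillings now follows from Theorem~\ref{weak}.
\end{proof}

\begin{thebibliography}{LMY}

\bibitem[AB]{AB}
L. Ahlfors and L. Bers,
{\em Riemann's mapping theorem for variable metrics},
Ann. of Math. {\bf72} (1960), 385--404.

\bibitem[CE]{CE}
K. Cieliebak and Ya. Eliashberg,
{\em From Stein to Weinstein and back},
Amer. Math. Soc. Colloq. Publ. {\bf59}, 2012.

\bibitem[DO]{DO}
K. Diederich and T. Ohsawa,
{\em On the displacement rigidity of Levi flat hypersurfaces --- the case of boundaries of disc bundles over compact Riemann surfaces},
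Publ. Res. Inst. Math. Sci. {\bf43} (2007), 171--180.

\bibitem[DE]{DE}
A. Douady and C. Earle,
{\em Conformally natural extension of homeomorphisms of the circle},
Acta Math. {\bf157} (1986), 23--48.

\bibitem[EE]{EE}
C. Earle and J. Eells,
{\em A fibre bundle description of Teichm\"uller theory},
J. Differential Geom. {\bf3} (1969), 19--43.

\bibitem[EM]{EM}
C. Earle and C. McMullen,
{\em Quasiconformal isotopies},
Holomorphic functions and moduli I, MSRI Publ. {\bf10}, Springer, 1988, 143--154.

\bibitem[GZ]{GZ}
H. Geiges and K. Zehmisch,
{\em Symplectic fillings of unit cotangent bundles of hyperbolic surfaces},
arXiv:2401.07687.

\bibitem[Gr]{Gr}
M. Gromov,
{\em Pseudoholomorphic curves in symplectic manifolds},
Invent. Math. {\bf82} (1985), 307--347.

\bibitem[Hi]{Hi}
R. Hind,
{\em Holomorphic filling of $\bfr\bfp^3$},
Commun. Contemp. Math. {\bf2} (2000), 349--363.

\bibitem[HLS]{HLS}
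H. Hofer, V. Lizan and J.-C. Sikorav,
{\em On genericity for holomorphic curves in four-dimensional almost-complex manifolds},
J. Geom. Anal. {\bf7} (1997), 149--159.

\bibitem[IS]{IS}
S. Ivashkovich and V. Shevchishin,
{\em Gromov compactness theorem for $J$-complex curves with boundary},
Internat. Math. Res. Notices (2000), no.~22, 1167--1206.

\bibitem[LS]{LS}
L. Lempert and R. Sz\H{o}ke,
{\em Global solutions of the homogeneous complex Monge--Amp\`ere equation and complex structures on the tangent bundle of Riemannian manifolds},
Math. Ann. {\bf290} (1991), 689--712.

\bibitem[LMY]{LMY}
T.-J. Li, C. Y. Mak and K. Yasui,
{\em Calabi--Yau caps, uniruled caps and symplectic fillings},
Proc. London Math. Soc. {\bf114} (2017), 159--187.

\bibitem[LO]{LO}
Y. Li and B. Ozbagci,
{\em Fillings of unit cotangent bundles of nonorientable surfaces},
Bull. London Math. Soc. {\bf50} (2018); arXiv:1609.01891.

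\bibitem[LVW]{LVW}
S. Lisi, J. Van Horn-Morris and C. Wendl,
{\em On symplectic fillings of spinal open book decompositions II: Holomorphic curves and classification},
arXiv:2010.16330.

\bibitem[Mc1]{Mc1}
D. McDuff,
{\em The structure of rational and ruled symplectic 4-manifolds},
J. Amer. Math. Soc. {\bf3} (1990), 679--712.

\bibitem[Mc2]{Mc2}
D. McDuff,
{\em The local behaviour of holomorphic curves in almost complex 4-manifolds},
J. Differential Geom. {\bf34} (1991), 143--164.

\bibitem[MW]{MW}
M. Micallef and B. White,
{\em The structure of branch points in minimal surfaces and in pseudoholomorphic curves},
Ann. of Math. {\bf141} (1995), 35--85.

\bibitem[NW]{NW}
K. Niederkr\"uger and C. Wendl,
{\em Weak symplectic fillings and holomorphic curves},
Ann. Sci. \'Ec. Norm. Sup\'er. {\bf44} (2011), 801--853.

\bibitem[OO]{OO}
T. Oba and B. Ozbagci,
{\em Canonical contact unit cotangent bundle},
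Adv. Geom. {\bf18} (2018); arXiv:1601.05574.

\bibitem[SV]{SV}
S. Sivek and J. Van Horn-Morris,
{\em Fillings of unit cotangent bundles},
Math. Ann. {\bf368} (2017), 1063--1080.

\bibitem[S1]{S1}
A. Stipsicz,
{\em On Stein fillings of the 3-torus $T^3$},
arXiv preprint, June 2001.

\bibitem[S2]{S2}
A. Stipsicz,
{\em Gauge theory and Stein fillings of certain 3-manifolds},
Turkish J. Math. {\bf26} (2002), 115--130.

\bibitem[W1]{W1}
C. Wendl,
{\em Strongly fillable contact manifolds and $J$-holomorphic foliations},
Duke Math. J. {\bf151} (2010), 337--384.

\bibitem[W2]{W2}
C. Wendl,
{\em Holomorphic curves in low dimensions},
Lecture Notes in Math. {\bf2216}, Springer, 2018.

\end{thebibliography}
\end{document}
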